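\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,amsfonts,mathtools}
\usepackage[margin=1.5in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\setenumerate{label=(\roman*),topsep=1pt,itemsep=1pt}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{con}[thm]{Construction}
\newtheorem{notn}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\ID}{\mathbb{D}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\dbar}{\overline{\partial}}
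\newcommand{\wt}[1]{\widetilde{#1}}

\begin{document}

\title{Sections and hyperbolicity of families over the disk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study proper holomorphic submersions $\pi: X \to \ID$. If $\pi$ is K\"ahler, we prove that a very general point of the central fibre lies on a holomorphic section over each smaller disk. If the fibres are Brody hyperbolic manifolds or normal crossings pairs, we find sections over the whole disk through every point. This extends S\l odkowski's holomorphic axiom of choice to all dimensions. It follows that the Kobayashi pseudodistance of the base of a smooth K\"ahler fibration is the quotient of that of the total space, that hyperbolicity descends along all proper holomorphic submersions, and that a question of Campana has a positive answer for smooth K\"ahler fibrations.

The sections are cut out of pseudo-holomorphic spheres in a fibration over $S^2$, which we obtain by folding the family back onto itself.
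\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Statement of Results}

By a \emph{family} we mean a proper surjective holomorphic submersion $f: X \to Y$ of connected complex manifolds whose fibres $X_y$ are connected. It is \emph{K\"ahler} if $X$ carries a closed real $(1,1)$-form that is positive on each fibre. Smooth projective morphisms are K\"ahler, and so are families with K\"ahler total space. We write $\ID_r = \{|t|<r\} \subset \IC$ for $0 < r \leq \infty$, and $\ID = \ID_1$. We prove two existence theorems for sections.

\begin{thm}\label{thm:Kahler}
Let $\pi: X \to \ID$ be a K\"ahler family. There is a countable union $Z$ of proper analytic subsets of $X_0$, depending only on $X_0$, such that for every $x \in X_0 \smallsetminus Z$ and every $r<1$, $\pi$ has a holomorphic section over $\ID_r$ through $x$. The same holds for every $x$ that lies on no rational curve of $X_0$.
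\end{thm}

The second theorem allows a boundary divisor and needs no K\"ahler form. A \emph{family of pairs} is a family $f: X \to Y$ with a union $D = D_1 \cup \dots \cup D_m$ of smooth closed hypersurfaces, $m \geq 0$, subject to the following condition. The manifold $X$ is covered by \emph{adapted} charts $(t,z)$, in which $f(t,z) = t$ and the $D_i$ that meet the chart are distinct hyperplanes $\{z_k = 0\}$. The fibres are \emph{Brody hyperbolic} if for all $y \in Y$ and all $I \subset \{1,\dots,m\}$, including $I = \varnothing$, every holomorphic map from $\IC$ to the stratum
\[ \Big( X_y \cap \bigcap_{i \in I} D_i \Big) \smallsetminus \bigcup_{j \notin I} D_j \]
is constant.

\begin{thm}\label{thm:Hyperbolic}
Let $\pi: (X,D) \to \ID_R$, $0 < R \leq \infty$, be a family of pairs with Brody hyperbolic fibres. Every point of $X \smallsetminus D$ lies on a holomorphic section over $\ID_R$ that is disjoint from $D$.
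\end{thm}

Neither theorem has a smallness assumption: the complex structure of the fibres may vary arbitrarily. This is what lets us compute the Kobayashi pseudodistance $d$ and the Kobayashi--Royden pseudometric $k$ of the base of a family.

\begin{thm}\label{thm:Kobayashi}
Let $f: (X,D) \to Y$ be a family of pairs and let $U = X \smallsetminus D$. Suppose that either
\begin{enumerate}[label=(\alph*)]
	\item $D = \varnothing$ and $f$ is K\"ahler, or
	\item the fibres are Brody hyperbolic.
\end{enumerate}
Then for all $p \in U$ and $y \in Y$,
\begin{equation}\label{eqn:Distance}
d_Y(f(p),y) = \inf_{q \in U_y} d_U(p,q).
\end{equation}
Moreover, for $p$ very general in its fibre in case (a), and for every $p \in U$ in case (b),
\begin{equation}\label{eqn:Metric}
k_Y(v) = \inf \{ k_U(w) \mid w \in T_pU, \ df(w) = v \} \quad \text{for all } v \in T_{f(p)}Y.
\end{equation}
\end{thm}

\begin{cor}\label{cor:Descent}
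Let $f: X \to Y$ be a family.
\begin{enumerate}
	\item If $X$ is Kobayashi hyperbolic, complete hyperbolic, taut, or Brody hyperbolic, then $Y$ has the same property.
	\item If $f$ is K\"ahler and $X$ is Kobayashi hyperbolic modulo a closed subset $W$, then $Y$ is Kobayashi hyperbolic modulo $\{y \mid X_y \subset W\}$.
\end{enumerate}
\end{cor}

\begin{cor}\label{cor:Campana}
Let $f: X \to Y$ be a K\"ahler family. If $d_{X_y} \equiv 0$ for a dense set of $y \in Y$, then $d_X = f^*d_Y$.
\end{cor}

\begin{cor}\label{cor:Hyperplanes}
Let $I$ be a set with at least $2n+1$ elements. For $i \in I$, let $L_i(t) \subset \IP^n$ be a hyperplane that depends holomorphically on $t \in \ID$. Suppose that for each $t$, no $n+1$ of the $L_i(t)$ have a common point. For every $x \notin \bigcup_i L_i(0)$, there is a holomorphic map $u: \ID \to \IP^n$ with $u(0) = x$ and $u(t) \notin L_i(t)$ for all $i$ and $t$.
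\end{cor}

\begin{rem}
Two problems on the Kobayashi pseudodistance lie behind these statements. The first is whether hyperbolicity passes from the total space of a fibration to its base. For locally trivial bundles this goes back to Kobayashi's book \cite{Kob70}, and it was proved by Royden \cite{Roy74} and Nag \cite{Nag82}. In that setting the bundle is trivial over any disk. For varying fibres, the algebraic counterpart belongs to Popa's conjectures \cite{Pop21}. Popa--Schnell \cite{PS22} and Park \cite{Par22} proved that being of (log) general type descends along smooth projective morphisms. Lang's conjectures \cite{Lan86} then predict that hyperbolicity and hyperbolicity modulo a proper subvariety descend as well. Corollary \ref{cor:Descent} confirms both predictions. For compact K\"ahler $X$, another route to part (i) is to combine the recent proof of Kobayashi's ampleness conjecture \cite{OAI26} with the hyperbolicity of moduli of canonically polarized manifolds \cite{VZ03,TY15}. That route does not give the equalities of Theorem \ref{thm:Kobayashi}, and we use none of these results.

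The second problem is a question of Campana \cite[Question 9.7]{Cam04a}. If the general fibre of a fibration has vanishing Kobayashi pseudodistance, is $d_X$ pulled back from the Kobayashi pseudodistance of the orbifold base? He treats rationally connected fibres and abelian fibrations over curves. A smooth fibration has trivial orbifold structure on its base, so Corollary \ref{cor:Campana} answers the question for all smooth K\"ahler fibrations.
\end{rem}

\begin{rem}
We describe the closest earlier work on sections. For $n=1$, Corollary \ref{cor:Hyperplanes} is the holomorphic axiom of choice of S\l odkowski \cite{Slo91}, the main step in his extension theorem for holomorphic motions. Earle--Kra--Krushkal \cite{EKK94} used it to lift disks in Teichm\"uller spaces, which covers our theorems when the fibres are hyperbolic curves. Chirka \cite{Chi04} reproved S\l odkowski's theorem by solving a non-linear $\dbar$-equation, and our equation \eqref{eqn:Local} is of the same kind. By Hubbard's theorem \cite{Hub76}, the universal curve over Teichm\"uller space has no holomorphic section in genus at least three. So the disk cannot be replaced by an arbitrary contractible Stein manifold.

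The persistence of the spheres $S^2 \times \{pt\}$ under deformations is Gromov's idea \cite{Gro85}. Seidel \cite{Sei97} and McDuff \cite{McD00} obtained sections of Hamiltonian fibrations over $S^2$, and hence of smooth projective families over $\IP^1$. Pieloch \cite{Pie21} allowed one singular fibre. We use his technique of changing a family symplectically outside the region of interest, finding pseudo-holomorphic curves there, and trimming them back to that region. Our compactness argument in the hyperbolic case is the rescaling method of Brody \cite{Bro78} and Green \cite{Gre77}. Lemma \ref{lem:Gluing} is a version for disks of the smoothing of free curves of Koll\'ar--Miyaoka--Mori \cite{KMM92}.
\end{rem}

\begin{rem}
We do not know whether one can always take $r=1$ or $Z = \varnothing$ in Theorem \ref{thm:Kahler}. Neither is needed for the applications. Our method does not address Campana's question in the presence of singular fibres.
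\end{rem}

\subsection{Sketch of proof}

\emph{Folding the family}: We map the sphere to the disk by a smooth map $g$ that is the identity on $\ID_r$ and then folds back to the origin. Although $g$ is not holomorphic, a connection on $X$ gives the pull-back $g^*X$ an almost complex structure. Its fibres are fibres of $\pi$, and it agrees with $X$ over $\ID_r$. So a pseudo-holomorphic section over the sphere restricts to a holomorphic section of $\pi$. Scaling $g$ to zero deforms $g^*X$ to the product $S^2 \times X_0$, which has one constant section through each point. We must show that this section survives the deformation.

\emph{The K\"ahler case}: Here the deformation is symplectic, and a Gromov--Witten invariant gives a stable curve through $x$. The curve consists of a section and some rational curves in the fibres. The difficulty is that $x$ may lie on one of the rational curves. For very general $x$, the rational quotient of $X_0$ lets us join $x$ to the section by a single free rational curve. We absorb this curve into the section by solving a gluing problem on an annulus.

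\emph{The hyperbolic case}: Here there may be no energy bound. However, if derivatives blow up during the deformation, then rescaling produces an entire curve in a stratum of a fibre. So the space of solutions is compact, and a count modulo two suffices. The same compactness lets $r$ tend to $R$.

\emph{Lifting chains of disks}: The Kobayashi pseudodistance is defined by chains of disks, and we lift the disks one at a time. Since the pseudodistance is continuous, it costs nothing in the limit to shrink each disk slightly and to move its center to a very general point.

\subsection{Structure of the exposition}

Part \ref{part:Sections} constructs the sections. Section \ref{sec:Fold} defines the folded family. Sections \ref{sec:Kahler} and \ref{sec:Hyperbolic} find spheres in it in the two cases, and Section \ref{sec:Proof} proves Theorems \ref{thm:Kahler} and \ref{thm:Hyperbolic}. Part \ref{part:Applications} deduces Theorem \ref{thm:Kobayashi} and the corollaries. Part \ref{part:Appendix} contains two standard analytic lemmas in the form that we need. Virtual techniques enter only through Theorem \ref{thm:GW}, so Theorem \ref{thm:Hyperbolic}, Corollary \ref{cor:Descent}(i) and Corollary \ref{cor:Hyperplanes} do not depend on them.

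\part{Pseudo-holomorphic sections}\label{part:Sections}

Throughout this part, $\pi: X \to \ID_R$ is a family whose fibres have dimension $n \geq 1$. We write $J$ for the complex structure of $X$ and $V = \ker(d\pi)$ for the vertical distribution.

\section{Folded families}\label{sec:Fold}

We explain how to pull back $X$ along a map that need not be holomorphic.

\begin{defn}
A \emph{connection} on $X$ is a smooth $J$-invariant subbundle $H \subset TX$ with $TX = V \oplus H$. We write $\eta^H$ for the lift to $H$ of a tangent vector $\eta$ of the base. For a smooth map $u$ into $X$, we write $d^Vu$ for the $V$-component of $du$.
\end{defn}

\begin{con}\label{con:PullBack}
Let $(\Sigma,j)$ be a Riemann surface and let $g: \Sigma \to \ID_R$ be smooth. Since $\pi$ is a submersion,
\[ P_g \coloneqq \{ (\zeta,p) \in \Sigma \times X \mid g(\zeta) = \pi(p) \} \]
is a smooth manifold. Its tangent bundle is $H_g \oplus V$, where $H_g$ consists of the vectors $(\xi, (dg\,\xi)^H)$ with $\xi \in T\Sigma$. The projection identifies $H_g$ with $T\Sigma$. Let $J_g$ be the almost complex structure that is $j$ on $H_g$ and $J$ on $V$.
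\end{con}

\begin{lem}\label{lem:PullBack}
\begin{enumerate}
	\item The projection $P_g \to \Sigma$ is $(J_g,j)$-holomorphic, and its fibre over $\zeta$ is the complex manifold $X_{g(\zeta)}$.
	\item A section $\zeta \mapsto (\zeta,u(\zeta))$ is $J_g$-holomorphic if and only if $d^Vu$ is complex linear.
	\item On any open set where $g$ is holomorphic, this condition says that $u$ is holomorphic.
	\item If $g \equiv 0$, then $(P_g,J_g)$ is the product $\Sigma \times X_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Items (i), (ii) and (iv) restate the construction. For (iii), write $du = d^Vu + (dg)^H$. Since $H$ is $J$-invariant, the map $\eta \mapsto \eta^H$ is complex linear. So the second summand is complex linear wherever $dg$ is.
\end{proof}

We call a smooth map $u: \Sigma \to X$ a \emph{solution over $g$} if $\pi \circ u = g$ and $d^Vu$ is complex linear. In holomorphic coordinates $(t,z)$ with $\pi = t$, the connection is $\{dz = a(t,z)\,dt\}$ for a smooth $\IC^n$-valued function $a$. So $u = (g,z)$ is a solution exactly when
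\begin{equation}\label{eqn:Local}
\dbar z = a(g,z)\, \dbar g.
\end{equation}

\begin{con}\label{con:Fold}
Let $S = \IC \cup \{\infty\}$ and fix $0<r<r'<R$. Choose $\tau_0 > r$ and a smooth function $\ell: [0,\infty) \to [0,r']$ such that
\begin{enumerate}
	\item $\ell(\tau) = \tau$ for $\tau \leq r$,
	\item $\ell' \geq 0$ on $[0,\tau_0]$ and $\ell(\tau_0) = r'$, and
	\item $\ell' \leq 0$ on $[\tau_0,\infty)$ and $\ell(\tau) = 0$ for large $\tau$.
\end{enumerate}
The \emph{fold} is the smooth map $g: S \to \ID_R$ given by $g(\tau e^{i\theta}) = \ell(\tau)e^{i\theta}$ and $g(\infty) = 0$. For $0 \leq s \leq 1$, set $g_s = s \cdot g$, and write $P_s$, $H_s$ and $J_s$ for the data of Construction \ref{con:PullBack} attached to $g_s$.
\end{con}

Notice that $g_s(0) = 0$ for all $s$. By Lemma \ref{lem:PullBack}, a solution over $g_1$ restricts to a holomorphic section of $\pi$ over $\ID_r$.

\section{Spheres in K\"ahler families}\label{sec:Kahler}

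We produce a section that reaches a given point up to a chain of rational curves.

\subsection{The input from Gromov--Witten theory}

We use the following consequence of the construction of Gromov--Witten invariants for general closed symplectic manifolds \cite{FO99,LT98}; see also \cite{McD00,HS22,Hir23}.

\begin{thm}\label{thm:GW}
Let $F$ be a closed connected manifold. Let $\Omega_s$, $0 \leq s \leq 1$, be a smooth path of symplectic forms on $S \times F$ such that $\Omega_0$ is a product form. For every $\Omega_1$-compatible almost complex structure, each point of $S \times F$ lies on the image of a genus zero stable pseudo-holomorphic map in the class $A = [S \times \{pt\}]$.
\end{thm}

We recall the reason. The genus zero invariant of the class $A$ with one point constraint is unchanged under deformations of the symplectic form and of the almost complex structure. It vanishes if the evaluation map misses a point. For a product almost complex structure, the stable maps in the class $A$ are the spheres $S \times \{y\}$. They are regular, and evaluation identifies their one-pointed moduli space with $S \times F$. So the invariant is $1$.

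\subsection{Sections up to rational curves}

\begin{notn}
\begin{enumerate}
	\item Let $R = 1$, and let $\omega$ be a closed real $(1,1)$-form on $X$ that is positive on the fibres.
	\item Let $H$ be the $\omega$-orthogonal complement of $V$. It is a connection because $\omega$ is $J$-invariant and is non-degenerate on $V$.
	\item Let $dA$ be the Euclidean area form of $\ID$. Define the curvature $c: X \to \IR$ by $\omega|_H = c \cdot (\pi^*dA)|_H$.
	\item Let $c_+(t)$ and $c_-(t)$ be the maximum and the minimum of $c$ on $X_t$. They are continuous in $t$.
\end{enumerate}
\end{notn}

\begin{prop}\label{prop:Chain}
Let $x \in X_0$, $r<1$ and $\varepsilon>0$. There is a holomorphic section $\sigma: \ID_r \to X$ such that
\begin{enumerate}
	\item $\sigma(0)$ equals $x$ or is joined to $x$ by a chain of rational curves in $X_0$, and
	\item $\displaystyle \int_{\ID_r} \sigma^*\omega \leq \int_{\ID_r} c_+ \, dA + \varepsilon$.
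\end{enumerate}
\end{prop}

\begin{proof}
Choose $r' \in (r,1)$ and form the fold of Construction \ref{con:Fold}. Let $\omega_s$ be the pull-back of $\omega$ to $P_s$. It is closed, the distributions $V$ and $H_s$ are $\omega_s$-orthogonal, and on $H_s \cong TS$ it equals $c \cdot g_s^*dA$. Let $\kappa$ be a positive area form on $S$, pulled back to $P_s$, and set
\[ \Omega_s \coloneqq \omega_s + K \kappa. \]
All the $P_s$ lie over one compact subset of $X$. So for $K$ large, $\Omega_s$ is positive on $H_s$ for every $s$. It is also compatible with $J$ on $V$, and $V$ and $H_s$ are $\Omega_s$-orthogonal. Hence $\Omega_s$ is symplectic and $J_s$ is $\Omega_s$-compatible.

The union of the $P_s$ maps to $[0,1] \times S$ by a proper submersion. So there are diffeomorphisms $S \times X_0 = P_0 \to P_s$ over $S$ that depend smoothly on $s$. Under them, the $\omega_s$ are pull-backs of $\omega$ along homotopic maps. Therefore
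\begin{equation}\label{eqn:ZeroArea}
\langle [\omega_1], A \rangle = \langle [\omega_0], A \rangle = 0.
\end{equation}
Since $\Omega_0$ is a product form, Theorem \ref{thm:GW} gives a genus zero stable $J_1$-holomorphic map to $P_1$ in the class $A$ that passes through $(0,x)$.

Its projection to $S$ is holomorphic of degree one. So exactly one component projects isomorphically to $S$, and that component is the graph of a solution $u$ over $g = g_1$. Each other component maps to a fibre, where it is constant or a rational curve. Set $\sigma \coloneqq u|_{\ID_r}$.

We check (i). If $u(0) \neq x$, then $(0,x)$ lies on a component that maps to the fibre over $0$. Follow the path in the dual tree from this component to the graph of $u$. The components before the last one map to fibres, and consecutive ones meet. So they all map to $X_0$, and they join $x$ to $u(0)$.

We check (ii). The components in the fibres have non-negative $\omega_1$-area, so $\int_S u^*\omega \leq 0$ by \eqref{eqn:ZeroArea}. For $\xi \in TS$,
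\[ u^*\omega(\xi,j\xi) = \omega(d^Vu\,\xi, J d^Vu\,\xi) + c(u) \cdot g^*dA(\xi,j\xi) \geq c(u) \cdot g^*dA(\xi,j\xi). \]
The form $g^*dA = \ell\ell' \, d\tau \wedge d\theta$ is non-negative for $r \leq \tau \leq \tau_0$, where $\ell$ rises from $r$ to $r'$. It is non-positive for $\tau \geq \tau_0$, where $\ell$ falls from $r'$ to $0$. Consequently,
\[ \int_{\ID_r} \sigma^*\omega \leq - \int_{S \smallsetminus \ID_r} c(u) \, g^*dA \leq \int_{\ID_{r'}} c_+ \, dA - \int_{\ID_{r'} \smallsetminus \ID_r} c_- \, dA. \]
This gives (ii) when $r'$ is close to $r$.
\end{proof}

\begin{rem}
The estimate (ii) is not needed below, but it is sharp. If $X = \ID \times F$ and $\omega = \omega_F + \pi^*dA$, then $c \equiv 1$ and every section over $\ID_r$ has area at least $\int_{\ID_r} dA$.
\end{rem}

\section{Spheres in hyperbolic families}\label{sec:Hyperbolic}

We now assume that $\pi: (X,D) \to \ID_R$ is a family of pairs with Brody hyperbolic fibres.

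\begin{notn}
Fix a Hermitian metric on $X$, and fix a connection $H$ that is tangent to every $D_i$. To build $H$, take the splitting of $d\pi$ given by $a \equiv 0$ in each adapted chart, and average these splittings with a partition of unity.
\end{notn}

If $D_i = \{z_k = 0\}$ in an adapted chart, then tangency says that $a_k$ vanishes on $\{z_k=0\}$. So $|a_k| \leq C|z_k|$ locally. By \eqref{eqn:Local}, a solution over $g$ locally satisfies
\begin{equation}\label{eqn:Similarity}
|\dbar z_k| \leq C \, |\dbar g| \, |z_k|.
\end{equation}

\subsection{Compactness}

\begin{lem}\label{lem:Compactness}
Let $\Sigma$ be a connected Riemann surface, exhausted by increasing open subsets $\Sigma_\nu$. Let $g_\nu: \Sigma \to \ID_R$ converge in $C^\infty_{loc}$ to $g_\infty: \Sigma \to \ID_R$. Let $u_\nu: \Sigma_\nu \to X \smallsetminus D$ be solutions over $g_\nu$ with $u_\nu(\zeta_0) = x$ for fixed $\zeta_0 \in \Sigma$ and $x \in X \smallsetminus D$. Then a subsequence converges in $C^\infty_{loc}$ to a solution $u: \Sigma \to X \smallsetminus D$ over $g_\infty$.
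\end{lem}

\begin{proof}
Since $\pi$ is proper, on each compact subset of $\Sigma$ the $u_\nu$ take values in a fixed compact subset of $X$. We make two observations about any sequence with the stated properties, apart from the point constraint.
\begin{enumerate}
	\item If the derivatives are locally uniformly bounded, then a subsequence converges in $C^\infty_{loc}$ to a solution in $X$. This follows from the Arzel\`a--Ascoli theorem and the interior Schauder estimates for $\dbar$, applied repeatedly to \eqref{eqn:Local}.
	\item For each $i$, such a limit either lies in $D_i$ or is disjoint from $D_i$. Indeed, by \eqref{eqn:Similarity} and Lemma \ref{lem:Hurwitz}, the preimage of $D_i$ under the limit is open. It is also closed.
\end{enumerate}
Since $x \notin D$, it now suffices to bound $|du_\nu|$ locally.

Suppose that this fails. After passing to a subsequence, there is a closed coordinate disk $\{|\zeta| \leq 1\} \subset \Sigma$ on which the maximum of $(1-|\zeta|)\,|du_\nu(\zeta)|$ tends to infinity. Let it be attained at $\zeta_\nu$, and assume that $\zeta_\nu$ converges. Set $M_\nu = |du_\nu(\zeta_\nu)|$ and
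\[ v_\nu(\zeta) \coloneqq u_\nu(\zeta_\nu + \zeta/M_\nu) \qquad \text{for } |\zeta| < (1-|\zeta_\nu|)M_\nu/2. \]
These domains exhaust $\IC$, and on them $|dv_\nu| \leq 2$ and $|dv_\nu(0)| = 1$. The $v_\nu$ are solutions over the maps $g_\nu(\zeta_\nu + \zeta/M_\nu)$, which converge in $C^\infty_{loc}$ to a constant $t$. By (i), a subsequence converges to a non-constant holomorphic map $\IC \to X_t$. By (ii), its image lies in a single stratum. This contradicts Brody hyperbolicity.
\end{proof}

\subsection{Existence}

\begin{prop}\label{prop:HyperbolicSphere}
Let $g$ be a fold and let $x \in X_0 \smallsetminus D$. There is a solution $u: S \to X \smallsetminus D$ over $g$ with $u(0) = x$.
\end{prop}

\begin{proof}
Let $U_0 = X_0 \smallsetminus D$. Parallel transport for $H$ along rays is defined because $\pi$ is proper, and it preserves $D$. It gives a diffeomorphism $X \smallsetminus D \cong \ID_R \times U_0$ over $\ID_R$. So maps $u: S \to X \smallsetminus D$ with $\pi \circ u = g_s$ are the maps $u = (g_s,w)$ with $w: S \to U_0$. Let $\sB$ be the connected component of the constant map in the Hilbert manifold
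\[ \{ w \in W^{2,2}(S,U_0) \mid w(0) = x \}. \]
Let $\sE \to [0,1] \times \sB$ be the Hilbert bundle with fibres $W^{1,2}(S, \Lambda^{0,1} \otimes u^*V)$. It has the smooth section
\[ \sS(s,w) \coloneqq (d^Vu)^{0,1}. \]
By elliptic regularity, the zeros of $\sS$ are smooth, so they are solutions over $g_s$. We verify the hypotheses of Lemma \ref{lem:Degree}.

First, the linearization of $\sS(s,\cdot)$ at a zero is a real linear Cauchy--Riemann operator on $u^*V$, restricted to the sections that vanish at $0$; see \cite[Section 3.1]{MS12}. Since $u$ is null-homotopic, $u^*V$ has degree zero. By the Riemann--Roch theorem \cite[Appendix C]{MS12}, the linearization is Fredholm of index $2n - 2n = 0$.

Second, the zero set of $\sS$ is compact, by Lemma \ref{lem:Compactness} with $\Sigma = S$.

Third, a zero with $s=0$ is a holomorphic map $S \to U_0$. Since $U_0$ contains no entire curve, it is the constant map $x$. The linearization there is the standard $\dbar$ on a trivial bundle. It is injective on sections that vanish at $0$, so it is an isomorphism.

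By Lemma \ref{lem:Degree}, $\sS(1,\cdot)$ has a zero.
\end{proof}

\section{Proof of main theorems}\label{sec:Proof}

To remove the chain of rational curves in Proposition \ref{prop:Chain}, we need two lemmas. We state them, prove Theorems \ref{thm:Kahler} and \ref{thm:Hyperbolic}, and then return to the lemmas. A holomorphic map $\varphi: \IP^1 \to F$ is \emph{free} if $H^1(\IP^1, \varphi^*TF(-1)) = 0$.

\begin{lem}\label{lem:Free}
Let $F$ be a connected compact K\"ahler manifold. There is a countable union $Z$ of proper analytic subsets of $F$ with the following property. If $x \notin Z$ and $y \neq x$ is joined to $x$ by a chain of rational curves, then there is a free map $\varphi: \IP^1 \to F$ with $\varphi(0) = y$ and $\varphi(\infty) = x$.
\end{lem}

\begin{lem}\label{lem:Gluing}
Let $r<r_1$, let $\sigma$ be a holomorphic section of $\pi$ over $\ID_{r_1}$, and let $\varphi: \IP^1 \to X_0$ be free with $\varphi(0) = \sigma(0)$. There is a holomorphic section $\wt{\sigma}$ over $\ID_r$ with $\wt{\sigma}(0) = \varphi(\infty)$.
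\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:Kahler}]
Let $Z \subset X_0$ be given by Lemma \ref{lem:Free}, and choose $r_1 \in (r,1)$. Proposition \ref{prop:Chain} gives a section $\sigma$ over $\ID_{r_1}$. If $\sigma(0) = x$, we are done. This is always the case when $x$ lies on no rational curve. Otherwise $\sigma(0)$ is joined to $x \notin Z$ by a chain of rational curves. Lemma \ref{lem:Free} replaces the chain by a free curve, and Lemma \ref{lem:Gluing} gives a section over $\ID_r$ through $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Hyperbolic}]
The automorphisms of $\ID_R$ act transitively, so we may assume that the given point $x$ lies over $0$. Let $r_\nu$ increase to $R$. Proposition \ref{prop:HyperbolicSphere}, applied to a fold that is the identity on $\ID_{r_\nu}$, gives a holomorphic section $\ID_{r_\nu} \to X \smallsetminus D$ through $x$. Apply Lemma \ref{lem:Compactness} with $\Sigma = \ID_R$, $\Sigma_\nu = \ID_{r_\nu}$ and $g_\nu$ the identity. The limit is the desired section.
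\end{proof}

\subsection{Replacing a chain by a free curve}

We use Campana's rational quotient \cite{Cam81,Cam92,Cam04b}. It is a dominant meromorphic map $q$ from $F$ to a compact complex manifold, with the following properties.
\begin{enumerate}
	\item On a dense Zariski open subset of $F$, $q$ is a proper holomorphic submersion onto its image, and its fibres there are rationally chain connected.
	\item Every rational curve in $F$ that meets a very general fibre is contained in that fibre.
\end{enumerate}

\begin{proof}[Proof of Lemma \ref{lem:Free}]
Choose $Z$ so that each $x \notin Z$ lies on a fibre $G$ for which (i) and (ii) hold. By (ii), a chain of rational curves that starts at $x$ stays in $G$. So $y \in G$.

A rationally chain connected compact K\"ahler manifold is projective \cite{Cam81}. In a rationally chain connected projective manifold, any finite set of points lies on a rational curve along which the tangent bundle is ample; see \cite{KMM92} and \cite[Theorem 4.27]{Deb01}. So there is $\varphi: \IP^1 \to G$ with $\varphi(0) = y$, $\varphi(\infty) = x$ and $\varphi^*TG$ ample. The normal bundle of $G$ in $F$ is trivial by (i). Hence $\varphi^*TF$ is an extension of a trivial bundle by an ample bundle, and $\varphi$ is free in $F$.
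\end{proof}

\subsection{Absorbing a free curve}

The new section will follow the curve $t \mapsto \varphi(\varepsilon/t)$ near $t = 0$, and will stay close to $\sigma$ elsewhere.

\begin{proof}[Proof of Lemma \ref{lem:Gluing}]
We first choose coordinates along $\sigma$. By Siu's theorem \cite{Siu76}, the Stein submanifold $\sigma(\ID_{r_1})$ has a Stein neighborhood. The bundle $\sigma^*V$ is holomorphically trivial. By Cartan's Theorem B, a frame of it extends to vertical holomorphic vector fields on this neighborhood. Composing their flows gives a ball $B \subset \IC^n$ about the origin and a holomorphic open embedding
\[ \Psi: \ID_r \times B \to X, \qquad \pi(\Psi(t,w)) = t, \qquad \Psi(t,0) = \sigma(t). \]

Next we deform $\varphi$. The bundle $\varphi^*TX$ is an extension of the trivial line bundle by $\varphi^*TX_0$, so $H^1(\varphi^*TX(-1)) = 0$. Thus $H^1(\varphi^*TX) = 0$, and $H^0(\varphi^*TX)$ surjects onto the fibre at $0$. Apply Kodaira's theorem \cite{Kod62} to the graph of $\varphi$ in $\IP^1 \times X$. It shows that the maps $\IP^1 \to X$ near $\varphi$ form a manifold with tangent space $H^0(\varphi^*TX)$. So evaluation at $0$ is a submersion at $\varphi$. A local section of it gives a neighborhood $N$ of $\sigma(0)$ in $X$ and a holomorphic map
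\[ \Phi: N \times \IP^1 \to X, \qquad \Phi(p,0) = p, \qquad \Phi(\sigma(0),\cdot) = \varphi. \]
Holomorphic functions on $\IP^1$ are constant, so $\pi(\Phi(p,\zeta)) = \pi(p)$. Hence for small $b, \delta>0$ with $3b<r$, we can write
\begin{equation}\label{eqn:Spray}
\Phi(\Psi(t,w),\zeta) = \Psi\big(t, w + \zeta \, Q(t,w,\zeta)\big),
\end{equation}
where $Q$ is holomorphic near the compact set $\{|t| \leq 3b, \ |w| \leq \delta, \ |\zeta| \leq \delta\}$.

Now we glue along the annulus $T = \{b<|t|<3b\}$. Split a bounded holomorphic map $\gamma: T \to \IC^n$ into the two parts of its Laurent series,
\[ \gamma^+ = \sum_{k \geq 1} \gamma_k t^k \quad \text{on } \{|t|<3b\}, \qquad \gamma^- = \sum_{k \leq 0} \gamma_k t^k \quad \text{on } \{|t|>b\}. \]
Write $\|\cdot\|$ for the supremum norm. Cauchy's estimates give $|\gamma^+| \leq 2\|\gamma\|$ for $|t| \leq 2b$, and $|\gamma^-| \leq 2\|\gamma\|$ for $|t| \geq 2b$. Since $\gamma = \gamma^+ + \gamma^-$ on $T$, we get $\|\gamma^\pm\| \leq 3\|\gamma\|$.

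Let $0<\varepsilon<b\delta$. For a holomorphic map $w: \ID_{3b} \to \IC^n$ with $\|w\| \leq \delta$, define on $T$
\[ \gamma_w(t) \coloneqq \frac{\varepsilon}{t} \, Q\Big(t,w(t),\frac{\varepsilon}{t}\Big). \]
There is a constant $C$, independent of $\varepsilon$, with $\|\gamma_w\| \leq C\varepsilon$ and $\|\gamma_w - \gamma_{w'}\| \leq C\varepsilon\|w-w'\|$. So for small $\varepsilon$, the map $w \mapsto -\gamma_w^+$ is a contraction of the complete metric space $\{\|w\| \leq \delta\}$. Let $w$ be its fixed point. Then $w(0) = 0$, and $w + \gamma_w = \gamma_w^-$ on $T$. Also $\gamma_w^-$ takes values in $B$ when $\varepsilon$ is small. Define
\[ \wt{\sigma}(t) \coloneqq \begin{cases} \Phi\big(\Psi(t,w(t)), \varepsilon/t\big), & |t|<3b, \\ \Psi\big(t,\gamma_w^-(t)\big), & b<|t|<r. \end{cases} \]
The first expression is holomorphic at $t=0$, because $\varepsilon/t$ is a holomorphic map to $\IP^1$. The two expressions agree on $T$ by \eqref{eqn:Spray}. So $\wt{\sigma}$ is a holomorphic section over $\ID_r$, and $\wt{\sigma}(0) = \Phi(\sigma(0),\infty) = \varphi(\infty)$.
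\end{proof}

\part{Applications}\label{part:Applications}

In this part, we apply the two existence theorems to families obtained by base change along a disk, and to arrangements of hyperplanes.

\section{The Kobayashi pseudodistance}

\subsection{Definitions}

We follow \cite{Kob98}. Let $\rho$ be the Poincar\'e distance on $\ID$, and let $M$ be a connected complex manifold. A \emph{chain} from $p$ to $q$ consists of holomorphic maps $h_1,\dots,h_N: \ID \to M$ and points $t_i \in \ID$ with
\[ h_1(0) = p, \qquad h_i(t_i) = h_{i+1}(0), \qquad h_N(t_N) = q. \]
The pseudodistance $d_M(p,q)$ is the infimum of $\sum_i \rho(0,t_i)$ over all chains. For a tangent vector $v$, $k_M(v)$ is the infimum of $1/\lambda$ over all $\lambda>0$ such that $\lambda v = h'(0)$ for a holomorphic map $h: \ID \to M$. Holomorphic maps do not increase $d$ or $k$, and $d_M$ is continuous on $M \times M$.

The manifold $M$ is \emph{Kobayashi hyperbolic modulo $W$} if $d_M(p,q) = 0$ with $p \neq q$ forces $p,q \in W$. It is \emph{Kobayashi hyperbolic} if this holds with $W = \varnothing$, and \emph{complete hyperbolic} if in addition all closed $d_M$-balls are compact. It is \emph{taut} if every sequence of holomorphic maps $\ID \to M$ has a subsequence that converges locally uniformly or diverges compactly. Each of the last three properties implies that $M$ is \emph{Brody hyperbolic}, that is, contains no non-constant entire curve.

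\subsection{Lifting disks}

\begin{lem}\label{lem:Lifting}
Under the hypotheses of Theorem \ref{thm:Kobayashi}, each fibre $U_y$ has a dense subset $U_y^\circ$ with the following property. For every holomorphic map $h: \ID \to Y$ with $h(0) = y$, every $p \in U_y^\circ$ and every $r<1$, there is a holomorphic map $\wt{h}: \ID_r \to U$ with $f \circ \wt{h} = h$ and $\wt{h}(0) = p$. In case (a), $U_y^\circ$ is the complement of a countable union of proper analytic subsets. In case (b), we can take $U_y^\circ = U_y$ and $r = 1$.
\end{lem}

\begin{proof}
Since $f$ is a submersion, $\ID \times_Y X \to \ID$ is a family with the fibres $X_{h(t)}$. Its sections are the lifts of $h$. In case (a), the pull-back of the $(1,1)$-form makes it a K\"ahler family, and we apply Theorem \ref{thm:Kahler}. The set $Z$ there depends only on $X_y$, and its complement is dense by Baire's theorem. In case (b), it is a family of pairs with Brody hyperbolic fibres, and we apply Theorem \ref{thm:Hyperbolic}.
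\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Kobayashi}]
In both formulas, the inequality $\leq$ holds because $f$ is holomorphic.

For \eqref{eqn:Distance}, take a chain $(h_i,t_i)$ of $N$ disks from $f(p)$ to $y$. Fix $\varepsilon>0$ and $r$ with $\max_i |t_i| < r < 1$. Set $p_0 = p$, and suppose that $p_{i-1} \in U$ has been chosen over $h_i(0)$. By continuity of $d_U$, there is $p' \in U^\circ_{h_i(0)}$ with $d_U(p_{i-1},p') < \varepsilon$. Lift $h_i$ over $\ID_r$ through $p'$, and set $p_i = \wt{h}_i(t_i)$. Then
\[ d_U(p_{i-1},p_i) \leq \varepsilon + \rho(0,t_i/r). \]
The point $p_N$ lies in $U_y$. So
\[ \inf_{q \in U_y} d_U(p,q) \leq N\varepsilon + \sum_{i=1}^N \rho(0,t_i/r). \]
Let $\varepsilon \to 0$ and $r \to 1$, and then take the infimum over chains.

For \eqref{eqn:Metric}, let $p \in U^\circ_{f(p)}$ and suppose that $h'(0) = \lambda v$. Lift $h$ over $\ID_r$ through $p$. The vector $w = \wt{h}'(0)/\lambda$ satisfies $df(w) = v$, and the disk $t \mapsto \wt{h}(rt)$ shows that $k_U(w) \leq 1/(r\lambda)$. Let $r \to 1$, and take the infimum over $h$.
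\end{proof}

\subsection{Proofs of the corollaries}

When $D = \varnothing$, the fibres are compact, so the infimum in \eqref{eqn:Distance} is attained.

\begin{proof}[Proof of Corollary \ref{cor:Descent}]
We begin with (ii). Suppose that $d_Y(y,y') = 0$ with $y \neq y'$. By \eqref{eqn:Distance}, for every $p \in X_y$ there is $q \in X_{y'}$ with $d_X(p,q) = 0$. Since $q \neq p$, we get $p \in W$. So $X_y \subset W$, and by symmetry $X_{y'} \subset W$.

For (i), each of the four hypotheses makes the fibres Brody hyperbolic. So case (b) of Theorem \ref{thm:Kobayashi} applies with $D = \varnothing$. The previous paragraph with $W = \varnothing$ shows that Kobayashi hyperbolicity descends. By \eqref{eqn:Distance}, each closed ball in $Y$ is the image of a closed ball in $X$, so completeness descends. For tautness, lift a sequence of disks in $Y$ to $X$ by Lemma \ref{lem:Lifting}, and pass to a subsequence of lifts that converges or diverges compactly. Since $f$ is proper, the same then holds for the disks in $Y$. Finally, Theorem \ref{thm:Hyperbolic} with $R = \infty$ lifts a non-constant entire curve in $Y$ to one in $X$.
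\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Campana}]
If $d_{X_y} \equiv 0$, then $d_X$ vanishes on $X_y \times X_y$. Since $f$ is a submersion, any two points in one fibre are limits of pairs of points in such fibres. By continuity, $d_X$ vanishes on every fibre. So $d_X(p,q)$ is unchanged when $q$ moves in its fibre, and \eqref{eqn:Distance} gives $d_X(p,q) = d_Y(f(p),f(q))$.
\end{proof}

\section{Moving hyperplanes}

We use the theorem of Green \cite{Gre72} that a holomorphic map $\IC \to \IP^e$ is constant if it omits $2e+1$ hyperplanes in general position.

\begin{proof}[Proof of Corollary \ref{cor:Hyperplanes}]
Let $I' \subset I$ be finite with at least $2n+1$ elements. Set $X = \ID \times \IP^n$ and $D_i = \{(t,p) \mid p \in L_i(t)\}$ for $i \in I'$. For each $t$, the linear forms that define any $n+1$ of the hyperplanes are independent. So $(X,\bigcup_i D_i) \to \ID$ is a family of pairs. A non-empty stratum of a fibre is a linear space $\IP^e$ with at least
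\[ (2n+1) - (n-e) \geq 2e+1 \]
hyperplanes in general position removed. By Green's theorem, the fibres are Brody hyperbolic.

Let $\sK_{I'}$ be the set of holomorphic maps $u: \ID \to \IP^n$ with $u(0) = x$ and $u(t) \notin L_i(t)$ for all $t \in \ID$ and $i \in I'$. It is non-empty by Theorem \ref{thm:Hyperbolic}. By Lemma \ref{lem:Compactness}, it is compact in the metrizable topology of locally uniform convergence. Since $\sK_{I' \cup I''} \subset \sK_{I'} \cap \sK_{I''}$, these compact sets have the finite intersection property. Any map in their intersection has the required properties.
\end{proof}

\part{Appendix}\label{part:Appendix}

\section{A Hurwitz theorem}

The following form of the similarity principle keeps limits of solutions away from the divisor.

\begin{lem}\label{lem:Hurwitz}
Let $z_\nu: \ID \to \IC$ be smooth, nowhere vanishing functions with $|\dbar z_\nu| \leq C|z_\nu|$ for a fixed constant $C$. If $z_\nu$ converges uniformly to $z$, then $z$ vanishes identically or vanishes nowhere.
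\end{lem}

\begin{proof}
Let $\beta_\nu$ be the Cauchy transform of the bounded function $\dbar z_\nu/z_\nu$, so that $\dbar \beta_\nu = \dbar z_\nu/z_\nu$ on $\ID$. The $\beta_\nu$ are uniformly bounded in $C^{0,1/2}$. So a subsequence converges uniformly to some $\beta$. The functions $e^{-\beta_\nu}z_\nu$ are holomorphic and nowhere zero, and they converge to $e^{-\beta}z$. The classical Hurwitz theorem applies.
\end{proof}

\section{Counting zeros modulo two}

We record the version of the invariance of the Fredholm degree that is used in Proposition \ref{prop:HyperbolicSphere}.

\begin{lem}\label{lem:Degree}
Let $\sB$ be a separable Hilbert manifold, and let $\sS$ be a smooth section of a Hilbert bundle over $[0,1] \times \sB$. Suppose that
\begin{enumerate}
	\item the linearization of $\sS(s,\cdot)$ at each zero is Fredholm of index zero,
	\item the zero set $\sZ$ of $\sS$ is compact, and
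	\item $\sS(0,\cdot)$ has exactly one zero, at which its linearization is an isomorphism.
\end{enumerate}
Then $\sS(1,\cdot)$ has a zero.
\end{lem}

\begin{proof}
Suppose not. The points of $\sZ$ where the linearization of $\sS$ is not surjective form a compact subset of $(0,1) \times \sB$. So there are smooth sections $e_1,\dots,e_N$, vanishing near $s=0$ and $s=1$, that span the cokernel at each point of $\sZ$. Near $\sZ \times \{0\}$, the set
\[ \Big\{ (s,w,\lambda) \in [0,1] \times \sB \times \IR^N \;\Big|\; \sS(s,w) + \sum_i \lambda_i e_i(s,w) = 0 \Big\} \]
is then a manifold of dimension $N+1$, with boundary at $s=0$. Let $\sK$ be a compact neighborhood of $\sZ \times \{0\}$ in this manifold.

The frontier of $\sK$ is compact and is disjoint from $\{\lambda = 0\}$. So for small $\lambda$, the fibre of the projection $\sK \to \IR^N$ over $\lambda$ misses the frontier. By (iii), the projection is a local diffeomorphism on the boundary $\{s=0\}$, and this fibre has exactly one point there. By Sard's theorem, we can choose a small regular value $\lambda$. Its fibre is a compact one-dimensional manifold with exactly one boundary point, which is impossible.
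\end{proof}

\end{document}
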